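\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\renewcommand\P{\mathbb{P}}
\newcommand\SU{{\rm SU}}
\newcommand\SO{{\rm SO}}
\newcommand\Sp{{\rm Sp}}
\newcommand\Spin{{\rm Spin}}
\newcommand\U{{\rm U}}
\newcommand\ind{\operatorname{ind}}
\newcommand\cB{\mathcal{B}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cJ{\mathcal{J}}
\newcommand\pair[2]{\langle #1,#2\rangle}

\begin{document}
\title{Non-displaceability of homogeneous Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

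\begin{abstract}
For an arbitrary compact connected group we give a condition on the weights of a representation under which the zero level of the moment map cannot be displaced by a Hamiltonian isotopy, in projective space or in a Fano quotient of the representation. We decide the condition for all Lagrangian orbits of simple groups in projective space.
\end{abstract}
\maketitle

\section*{Introduction}

A subset of a closed symplectic manifold is \emph{non-displaceable} if it meets its image under every Hamiltonian diffeomorphism. The basic examples in projective space, $\R\P^n$ \cite{Gi} and the Clifford torus \cite{BEP,Ch}, are orbits of compact groups of isometries. Bedulli and Gori \cite{BG} related Lagrangian orbits to open Stein orbits of the complexified group, and listed those of simple groups. Evans and Lekili \cite{EL1} asked whether such orbits have a Floer theory as rich as that of toric fibres, which can be read off from a polytope \cite{CO}.

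For nonabelian groups the answers have come one family at a time, and they depend on a prime. The $\SU(2)$-orbit in $\C\P^3$ is detected in characteristics $5$ \cite{EL1} and $2$ \cite{Ko}. The orbit ${\rm PSU}(n)\subset\C\P^{n^2-1}$ is non-displaceable when $n$ is a prime power \cite{Ir,EL2,ME}. Further families are treated in \cite{Sm1,Sm2}. The general theorem of \cite{EL2} says that a free orbit generates a summand of the Fukaya category as soon as it is nonzero there, but it does not say when this happens.

We prove a non-displaceability criterion for all compact connected groups and all stabilizers. Let $V$ be a Hermitian space of dimension $N$, and let $K\subset\SU(V)$ be compact and connected, with maximal torus $T$. A weight $\nu$ of $V$ defines a line bundle on $K/T$, whose first Chern class we also call $\nu$. For a coweight $\lambda$ put
\[
c_\lambda=\prod_\nu(1+\nu)^{\lfloor\pair\nu\lambda\rfloor}\in H^*(K/T;\Z).
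\]
We say that $K$ \emph{satisfies $(C_p)$} if $c_\lambda\equiv1$ modulo the prime $p$ for every $\lambda$.

\begin{theorem}\label{proj}
Let $K_1,K_2\subset\SU(V)$ satisfy $(C_p)$ for the same $p$, and let $\mu_1,\mu_2$ be their standard moment maps on $\P(V)$. Then
$\varphi(\mu_1^{-1}(0))\cap\mu_2^{-1}(0)\neq\emptyset$
for every Hamiltonian diffeomorphism $\varphi$ of $\P(V)$.
\end{theorem}

A minimal Lagrangian $K$-orbit is the whole zero level of the moment map \cite[Section 2]{BG}. So under $(C_p)$ it is non-displaceable. It also meets every Hamiltonian image of the Clifford torus, since tori satisfy $(C_p)$ for all $p$.

Theorem \ref{proj} is a special case of a result on quotients of $V$. Let $G\subset\U(V)$ be compact, connected and contain the scalars. For $\zeta\in\mathfrak g$ put
\[
\mu(z)(\zeta)=\tfrac1{2i}\pair{\zeta z}z,\qquad\tau(\zeta)=\tfrac1{2i}\operatorname{tr}\zeta .
\]
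Let $G'\subset G$ be a closed normal subgroup acting freely on the set where $\mu=\tau$ on $\mathfrak g'$, which we assume compact and nonempty. Let $X$ be the symplectic quotient, and put $L_G=\mu^{-1}(\tau)/G'\subset X$. Toric Fano manifolds, Grassmannians and flag manifolds of type $A$ arise as such $X$.

Let $G_s$ be the universal cover of $[G,G]$. Let $x\in G$ have prime order $p$ and fix no nonzero vector. Its centralizer $G_x$ in $G_s$ is connected, because $G_s$ is simply connected. Choose a maximal torus of $G$ containing $x$, and write $\nu(x)=e^{2\pi ia_\nu/p}$ with $a_\nu\in\F_p^\times$.

\begin{definition}
The element $x$ is \emph{admissible for $G$} if
\begin{enumerate}
\item[(B1)] $\prod_\nu a_\nu^{\pair\nu{\alpha^\vee}}=1$ in $\F_p$, for every coroot $\alpha^\vee$ of $G_s$;
\item[(B2)] $\prod_\nu(1+\nu/a_\nu)^{\lfloor\pair\nu\lambda\rfloor}=1$ in the mod $p$ cohomology of the flag manifold of $G_x$, for every coweight $\lambda$ of $G_x$.
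\end{enumerate}
\end{definition}

Condition (B1) is a system of Bethe equations \cite{NS} over $\F_p$, and (B2) is its infinitesimal form along $G_x$.

\begin{theorem}\label{main}
Let $G_1,G_2$ be two groups as above, with the same subgroup $G'$. If some $x\in G'$ is admissible for both, then $\varphi(L_{G_1})\cap L_{G_2}\neq\emptyset$ for every Hamiltonian diffeomorphism $\varphi$ of $X$.
\end{theorem}

The sets $L_G$ need not be smooth or Lagrangian. For a torus both conditions are empty, and one recovers the non-displaceability of monotone toric fibres \cite{EP}. Corollary \ref{products} gives examples for every group and every representation. For the orbits of \cite{BG} the outcome is as follows.

\begin{theorem}\label{list}
Among the linear actions of simple groups listed in \cite[Table 1]{BG}, those satisfying $(C_p)$ for some $p$ are exactly the ones in Table $1$ below. Their Lagrangian orbits are non-displaceable.
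\end{theorem}

We know of no earlier proof for the orbits of $\SU(6)$ on $\Lambda^3\C^6$, of $\Spin(n)$ for $n=10,11,12,14$, of ${\rm E}_6$ and of ${\rm E}_7$. We do not prove a converse to Theorem \ref{main}, and we do not decide whether the orbits outside Table 1 are displaceable.

The proof uses no holomorphic curves. Its tools are the generating functions of Chaperon \cite{Cha} and the cohomological index of Givental \cite{Gi}, taken modulo $p$ as in \cite{GKPS}. We add a path in $G$ as a Lagrange multiplier, as Frauenfelder does in Floer theory \cite{Fr}. The idea that the homology of the based loop group governs the problem is due to Teleman \cite{Te} and to Evans and Lekili \cite{EL2}. The main new step is Proposition \ref{bound}: for admissible $x$ the index stays bounded, however long the paths are allowed to be.

Section 1 collects what we need on generating functions, and Section 2 proves the bound. Section 3 contains the proofs of Theorems \ref{proj} and \ref{main}, and Section 4 that of Theorem \ref{list}.

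\smallskip
\noindent\emph{Notations and conventions.} Weights are counted with multiplicity. A coweight is a rational combination of coroots which is integral on the roots. We write $u\cdot v=\operatorname{Re}\pair uv$, and the flow of $H$ is $\dot z=i\nabla H$. The group $\Gamma$ generated by $x$ acts on maps and on $G_s$ by conjugation. Unless stated otherwise, cohomology is \v Cech cohomology with coefficients in $\F_p$, and $h\in H^2(B\Gamma)$ is the Euler class of $x\mapsto e^{2\pi i/p}$. Paths are defined on $[0,1]$ and start at the identity. A \emph{family} is a continuous equivariant map from a compact $\Gamma$-space.

\section{Generating functions}

A \emph{conical map} is the time-one map of a Hamiltonian on $V\setminus\{0\}$ which is smooth and homogeneous of degree $2$. Let $\sigma$ be a conical map that is either $C^1$-close to the identity on the unit sphere, or unitary without the eigenvalue $-1$. Then $z\mapsto w=(z+\sigma z)/2$ is a homeomorphism of $V$, and there is a unique $C^1$ function $f_\sigma$, homogeneous of degree $2$, with
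\[
\sigma z-z=i\nabla f_\sigma(w)
\]
(see \cite{Gi,GKPS,Al}). For unitary $\sigma=(1+iB)(1-iB)^{-1}$ we have $f_\sigma(w)=\pair{Bw}w$. In particular $f_{e^{i\theta}}(w)=\tan(\theta/2)|w|^2$. Differentiating along unitary maps with $\dot\sigma=\zeta\sigma$ gives
\begin{equation}\label{HJ}
\dot f_\sigma(w)=\mu(\sigma z)(\zeta).
\end{equation}

For a tuple $\sigma=(\sigma_1,\dots,\sigma_M)$ of such maps, with $M$ odd, define on $V^M$, as in \cite{Al},
\[
F_\sigma(v)=\sum_{j\in\Z/M}\Big(f_{\sigma_j}\Big(\frac{v_j+v_{j+1}}2\Big)+\frac12\,v_j\cdot iv_{j+1}\Big).
\]
Define $z_j$ by $z_j+\sigma_jz_j=v_j+v_{j+1}$. Since $M$ is odd, $v\mapsto(z_j)$ is a homeomorphism. A direct computation gives
\begin{equation}\label{crit}
\nabla_{v_j}F_\sigma=i(z_j-\sigma_{j-1}z_{j-1}).
\end{equation}
So critical points correspond to fixed points of the product $\sigma_M\cdots\sigma_1$.

For a compact free $\Gamma$-space $A$, let $\ind A$ be the least $j$ with $h^j=0$ in $H^*_\Gamma(A)$. An equivariant map $A\to A'$ gives $\ind A\le\ind A'$. The unit sphere $S(E)$ of a subrepresentation $E\subset V^M$ has index $\dim_\C E$. For a family of tuples parametrized by $P$ we put
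\[
A(\sigma)=\{(y,v)\in P\times S(V^M):F_{\sigma(y)}(v)\ge0\}.
\]
When the tuple is unitary, $F_\sigma$ is a Hermitian form. We then write $E(\sigma)$ for the sum of its eigenspaces with eigenvalue $\geq0$.

\begin{lemma}\label{basic}
The following hold for unitary tuples.
\begin{enumerate}
\item If $\sigma_j=e^{2\pi i\theta_j}$ with $|\theta_j|<\frac12$, then $\dim E(\sigma)=N\big(\frac{M+1}2+\lfloor\sum\theta_j\rfloor\big)$.
\item If the dimension of the fixed space of the product is locally constant on $P$, then $E(\sigma)$ is a $\Gamma$-vector bundle, and $A(\sigma)$ retracts equivariantly onto its sphere bundle by a deformation.
\item A homotopy of families which leaves the products unchanged does not change $\ind A(\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If all $\theta_j$ vanish, the eigenvalues are proportional to $\sin(2\pi l/M)$, $l\in\Z/M$, and the formula holds. By \eqref{HJ} and \eqref{crit}, $N$ eigenvalues cross zero upwards whenever $\sum\theta_j$ increases through an integer, and there are no other crossings.

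(2) By \eqref{crit} the nullity of $F_\sigma$ is locally constant, so $E(\sigma)$ is a bundle. For the retraction, shrink the negative component of $v$ to zero and normalize.

(3) Form $A$ over $P\times[0,1]$. By (2), over each point of $P$ the inclusion of either end is a homotopy equivalence. The Leray spectral sequence over $P$ shows that both inclusions are isomorphisms in cohomology, hence in equivariant cohomology.
\end{proof}

A family of paths $\beta$ in $\U(V)$ gives, for large odd $M$, a family of tuples $\sigma_j=\beta(\frac jM)\beta(\frac{j-1}M)^{-1}$, its \emph{discretization}. We write $E(\beta)$ and $A(\beta)$ accordingly. Let $e$ denote the equivariant Euler class. For a family of loops $\delta$ put
\[
\varepsilon(\delta)=e(E(\delta))/e(E(1))\in H^*_\Gamma(P)[h^{-1}].
\]
The denominator, which belongs to the constant path, is a nonzero multiple of a power of $h$.

\begin{lemma}\label{mult}
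Let $\delta$ be a family of loops, and let $\beta$ be a family of paths such that $\dim\ker(\beta(1)-1)$ is locally constant. For large $M$ the pointwise product satisfies $e(E(\delta\beta))=\varepsilon(\delta)\,e(E(\beta))$.
\end{lemma}
\begin{proof}
Let $R_\theta$ be the rotation of $V\oplus V$ by the angle $\theta\in[0,\frac\pi2]$. The paths $R_\theta(\delta\oplus1)R_\theta^{-1}(\beta\oplus1)$ join $\delta\beta\oplus1$ to $\beta\oplus\delta$, and their endpoints do not move. Hence $E(\delta\beta)\oplus E(1)\cong E(\beta)\oplus E(\delta)$.
\end{proof}

We recall a theorem of Bott \cite{Bo}. Let $H$ be a compact connected group. A coweight $\lambda$ defines the path $\lambda(s)=\exp(2\pi s\lambda)$, and a family of null-homotopic loops $\delta_\lambda(g)=g\lambda g^{-1}\lambda^{-1}$ parametrized by the flag manifold of $H$. \emph{The images of these families generate the Pontryagin ring $H_*(\Omega_0H;\Z)$.} It is enough to take, for each simple factor, one \emph{generating} coweight, that is, one on whose Weyl orbit each root of that factor takes the value $1$.

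\begin{lemma}\label{trivial}
Let $x$ be admissible, and let $\delta$ be a family of loops in $G_x$ parametrized by a compact polyhedron $P$ with trivial action. Then $\varepsilon(\delta)=1$ for all large $M$.
\end{lemma}
\begin{proof}
If $\lambda$ lies in the coroot lattice of $G_s$, then $\sum_\nu\pair\nu\lambda=0$. Lemma \ref{basic}(1), applied to each weight line, and (B1) give
$\varepsilon(\lambda)=\prod(a_\nu h)^{\pair\nu\lambda}=1$.
Every component of $\Omega G_x$ contains such a loop. By Lemma \ref{mult} we may therefore assume that $\delta$ takes values in $\Omega_0G_x$.

Now let $\lambda$ be a coweight of $G_x$. The path $g\lambda g^{-1}$ acts by scalars on the line bundles given by the weights, whose sum is the trivial bundle $V$. Lemmas \ref{basic}(1) and \ref{mult} give
\begin{equation}\label{weights}
\varepsilon(\delta_\lambda)=\frac{e(E(g\lambda g^{-1}))}{e(E(\lambda))}=\prod_\nu\Big(1+\frac{\nu}{a_\nu h}\Big)^{\lfloor\pair\nu\lambda\rfloor}.
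\end{equation}
This equals $1$ by (B2). By Lemma \ref{mult}, $\varepsilon=1$ also on pointwise products of such families.

By Bott's theorem there is a compact polyhedron $Q\to\Omega_0G_x$ which receives $P$ and finitely many of these products, and in which the image of $H_*(P)$ lies in the sum of the images of their homologies. For large $M$ the class $\varepsilon-1$ is defined on $Q$. It vanishes on the products, hence on $P$.
\end{proof}

\begin{remark}\label{generating}
The proof needs (B2) only for generating coweights, and \eqref{weights} then gives it for all coweights. So it suffices to test $(C_p)$ on generating coweights. In the same way, $(C_p)$ passes to closed connected subgroups.
\end{remark}

\section{A bound for the index}

Put $\mathfrak g_0=\mathfrak g\cap\mathfrak{su}(V)$, let $\mathfrak z$ be its centre, and let $\widehat G=G_s\times\mathfrak z$. This group acts on $V$. Let $T_s$ be the chosen maximal torus of $G_s$, and let $\Delta$ be the alcove, so that $\xi\mapsto\exp(2\pi\xi)$ identifies $\Delta$ with the set of conjugacy classes of $G_s$. Let $\mathcal L$ be the group of polynomial loops in $G_s$, of period $1$. We consider the set $\cB$ of paths
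\begin{equation}\label{special}
\beta(s)=\gamma(s)\exp(2\pi s\xi)\gamma(0)^{-1},\qquad\gamma\in\mathcal L,\quad\xi\in\Delta\times\mathfrak z.
\end{equation}
Equivalently, $\beta$ extends to $\R$ with $\beta(s+1)=\beta(s)\beta(1)$, its $\mathfrak z$-component is linear, and the matrix coefficients of its $G_s$-component are finite sums of exponentials $e^{i\theta s}$.

Let $\cF_n\subset\mathcal L/T_s$ be the union of the Schubert cells $C_w\cong\C^{\ell(w)}$, for $w$ in the affine Weyl group with $\ell(w)\le n$. Let $Y$ be the product of $\Delta$ with the closed ball of radius $n$ in $\mathfrak z$. Let $\cB_n\subset\cB$ be the image of $\cF_n\times Y$ under \eqref{special}, with projection $\pi:\cB_n\to Y$. We use the following standard consequences of the Bruhat decomposition \cite{Mi}, \cite[Chapter 8]{PS}.
\begin{enumerate}
\item[(a)] A subset of $\cB$ with bounded frequencies $\theta$ and bounded $\mathfrak z$-component lies in some $\cB_n$.
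\item[(b)] The space $\cB_n$ is obtained by attaching, in order of length, the sets $C_w\times(Y\setminus Y_w)$. Here $Y_w$ is the union of the facets of $Y$ whose reflections $s$ satisfy $\ell(ws)<\ell(w)$.
\item[(c)] The map $\cF_n\to\pi^{-1}(\xi)$ sends the cells $C_w$ with $\xi\notin Y_w$ isomorphically onto the cells of the fibre.
\end{enumerate}
All these cells have even dimension, and $\Gamma$ acts through a torus. So $H_\Gamma^*(\pi^{-1}(\xi))$ and $H^*_\Gamma(\cF_n)$ are free over $H^*(B\Gamma)$, and by (c) the first is a direct summand of the second.

\begin{lemma}\label{acyclic}
Let $\cH$ be the Leray sheaf of $\pi$ on $Y$, with stalks $H^*_\Gamma(\pi^{-1}(\xi))$. Then $H^i(Y;\cH)=0$ for $i>0$.
\end{lemma}
\begin{proof}
By (b), $R^q\pi_*\F_p$ vanishes for odd $q$. For $q=2l$ it is the sum, over $\ell(w)=l$, of the constant sheaves on $Y\setminus Y_w$ extended by zero. By the freeness just noted, each graded piece of $\cH$ has a finite filtration whose quotients are sums of these sheaves. It remains to see that $H^i(Y,Y_w)=0$ for $i>0$.

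For $w=1$ the set $Y_w$ is empty and $Y$ is convex. Otherwise $Y_w$ omits at least one facet in each simple factor, because an irreducible affine Weyl group has no longest element. The facets in $Y_w$ then have a common point, so $Y_w$ is contractible.
\end{proof}

\begin{proposition}\label{bound}
Let $x$ be admissible, and let $A_t$ be the set $A(\cdot)$ of the family of paths $e^{2\pi its}\beta(s)$, $\beta\in\cB_n$. There is a constant $c$, depending only on $G$ and $V$, such that for all $n$ and $t$, and all sufficiently large odd $M$,
\[
\ind A_t\le N\big(\tfrac{M+1}2+t\big)+c.
\]
\end{proposition}
\begin{proof}
Put $\rho(t)=\lceil N(\frac{M+1}2+t)\rceil$ and $c_1=\dim_\C G_s/T_s$. Put also $c_0=N+1+c_1$ and $d=\dim Y$. We take $M$ large enough for the whole interval $[t,t+2dc_0]$.

\emph{Step 1: the fibres.} Fix $\xi\in Y$. On $\pi^{-1}(\xi)$ the endpoints are all conjugate, so $E$ is a bundle there. The fibre is connected and contains the path $\exp(2\pi s\xi)$. Hence $E$ has rank
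\[
r=N\tfrac{M+1}2+\textstyle\sum_\nu\lfloor\pair\nu\xi+t\rfloor .
\]
Since $\sum_\nu\pair\nu\xi=0$, we have $|r-\rho(t)|\le N+1$.

Pull $E$ back to $\cF_n$, and write the path as $\delta\beta_0$, where
\[
\delta(s)=\gamma(s)\gamma(0)^{-1},\qquad\beta_0(s)=e^{2\pi its}\gamma(0)\exp(2\pi s\xi)\gamma(0)^{-1}.
\]
On the fixed set of $\Gamma$ in $\cF_n$, which is a compact polyhedron, $\delta$ takes values in $\Omega G_x$. By Lemma \ref{trivial} and the localization theorem, $\varepsilon(\delta)=1$ on $\cF_n$. Note that $\delta$ does not depend on $\xi$ or $t$.

Lemma \ref{mult} now gives $e(E)=e(E(\beta_0))$, a class pulled back from $G_s/T_s$. It becomes invertible when $h$ is inverted, because $\Gamma$ acts freely off the zero section. Thus $e(E)=h^ru$, where $u$ is a unit of degree $0$ in $H^*_\Gamma(G_s/T_s)[h^{-1}]$. The module $H^*_\Gamma(G_s/T_s)$ is free on generators of degree at most $2c_1$, so it contains $h^{c_1}u$ and $h^{c_1}u^{-1}$. Since $\cH_\xi$ is a direct summand of the free module $H^*_\Gamma(\cF_n)$, we obtain
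\begin{equation}\label{sandwich}
h^{\rho(t)+c_0}\cH_\xi\subset e(E)\,\cH_\xi\subset h^{\rho(t)-c_0}\cH_\xi .
\end{equation}
In particular $e(E)$ is not a zero divisor. By Lemma \ref{basic}(2) and the Gysin sequence, the fibre of $A_t\to Y$ over $\xi$ has equivariant cohomology $\cH_\xi/e(E)\cH_\xi$.

\emph{Step 2: the base.} By Step 1 the Leray sheaf of $A_t\to Y$ is a quotient $\cH/\cJ_t$, and \eqref{sandwich} gives
\[
\cJ_{t+2c_0}\subset h^{\rho(t)+c_0}\cH\subset\cJ_t .
\]
By \eqref{HJ} we have $A_t\subset A_{t+2c_0}$. The induced map of Leray sheaves factors through $\cH/h^{\rho(t)+c_0}\cH$. This sheaf has no higher cohomology, by Lemma \ref{acyclic} and the injectivity of multiplication by $h$. So the restriction from $A_{t+2c_0}$ to $A_t$ is zero on the columns $E_2^{i,*}$, $i>0$, of the Leray spectral sequence. It therefore sends the $i$-th step of the Leray filtration into the $(i+1)$-st, for every $i\geq1$.

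Let $j=\rho(t+2dc_0)+c_0$. By \eqref{sandwich} the class $h^j$ vanishes on every fibre of $A_{t+2dc_0}$, so it lies in the first step of the filtration. After $d$ restrictions it lies in step $d+1$, which is zero. Hence $\ind A_t\le j$, and we can take $c=2Ndc_0+c_0+1$.
\end{proof}

The next lemma allows us to apply this bound to arbitrary paths.

\begin{lemma}\label{lift}
Let $\kappa$ be a family of paths in $\widehat G$ parametrized by $P$. Suppose that $P$ contracts equivariantly to a fixed point at which $\kappa$ is the constant path. Then $\kappa$ is equivariantly homotopic, with fixed endpoints, to a family in some $\cB_n$.
\end{lemma}
\begin{proof}
We first construct equivariant local sections of the endpoint map $\cB\to\widehat G$. Write a given element as $g=e^\zeta$. If $\Gamma$ fixes $g$, we choose $\zeta$ fixed too, which is possible since $G_x$ is connected. An element near $g$ is uniquely of the form $e^{\eta}ge^{\eta'}e^{-\eta}$, with $\eta'$ small in the centralizer of $g$ in $\mathfrak g_0$ and $\eta$ small in its orthogonal complement. The path $e^\eta e^{s\zeta}e^{s\eta'}e^{-\eta}$ lies in $\cB$, by the second description of $\cB$. This section is equivariant for the stabilizer of $g$, so it extends equivariantly near $\Gamma g$. Its frequencies are bounded.

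Two paths of $\cB$ with the same endpoint differ by a based polynomial loop, and these loops act on $\cB$ by left multiplication. So a local section $b$ moves the endpoint of $\beta$ to $g'$ by the equivariant formula $\beta\mapsto\beta\,b(\beta(1))^{-1}b(g')$.

Let $y^u$, $u\in[0,1]$, be the contraction, with $y^0$ the fixed point and $y^1=y$. The usual proof of the covering homotopy theorem, with an invariant partition of unity, lifts $u\mapsto\kappa_{y^u}(1)$ to $\cB$ by finitely many of these operations, starting from the constant path. By (a) we obtain a family $\beta_y\in\cB_n$ with $\beta_y(1)=\kappa_y(1)$, constant at the fixed point. Then $\beta_{y^u}\kappa_{y^u}^{-1}\kappa_y$ is the required homotopy.
\end{proof}

\section{Existence of intersections}

Let $\mu_0$ be the restriction of $\mu$ to $\mathfrak g_0$, and put $Z=\mu_0^{-1}(0)\setminus\{0\}$. Then $\mu^{-1}(\tau)=\{z\in Z:|z|^2=N\}$.

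\begin{proposition}\label{leafwise}
Let $x$ be admissible for $G$, and let $\Phi$ be the conical map of a $\Gamma$-invariant Hamiltonian. Then $\Phi(z)\in G\cdot z$ for some $z\in Z$.
\end{proposition}
\begin{proof}
Suppose not. By compactness there is $b>0$ such that
\begin{equation}\label{gap}
|\mu_0(z)|\ge b|z|^2\quad\text{whenever }\Phi(z)\in G\cdot z .
\end{equation}
Write $\Phi=\sigma_a\cdots\sigma_1$, where the $\sigma_j$ commute with $x$ and are so close to the identity that
\begin{equation}\label{small}
f_{-i}(w)=-|w|^2\le f_{\sigma_j}(w)\le|w|^2=f_i(w).
\end{equation}
Give $\widehat G$ a bi-invariant metric, and let $U$ be the closed ball of radius $\epsilon$ about the identity. We take $2\epsilon$ below the injectivity radius, and so small that the eigenvalues on $V$ of the elements of the ball of radius $2\epsilon$ have argument less than $\pi/4$ in absolute value. Put $\Lambda=2\pi/b$, and fix $0<\theta<\frac14$ with $\Lambda\theta\le\epsilon$.

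For $m\ge1$ and odd $M\geq a+m$, let $F$ be the generating function of the $M$-tuple
\[
(\sigma_1,\dots,\sigma_a,\ e^{2\pi i\theta_1}k_1,\dots,e^{2\pi i\theta_m}k_m,\ 1,\dots,1).
\]
Let $A'$ be the set $\{F\ge0\}\subset S(V^M)$ when all $k_j=1$ and all $\theta_j=\theta$. Let $A''$ be the set $\{F\geq0\}\subset U^m\times S(V^M)$ when all $\theta_j=0$.

\emph{Step 1: there is an equivariant map $A'\to A''$.} We lower $\theta_1,\dots,\theta_m$ from $\theta$ to $0$, one after the other, at unit speed. While $\theta_j$ decreases, we move $k_j$ and $v$ along a time-dependent invariant vector field, which may depend on the other variables. We require that its $k_j$-component has length at most $\Lambda$, and that the total derivative of $F$ is positive wherever $F=0$. These conditions are convex and the second is open. Using a partition of unity and averaging over $\Gamma$, it is enough to satisfy them at each point of $\{F=0\}$.

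If $\nabla_vF\neq0$, this vector is tangent to the sphere by Euler's identity, and a large multiple of it will do. If $\nabla_vF=0$, then by \eqref{crit} the $z_l$ form a closed trajectory of the tuple. Hence $\Phi(z_1)\in G\cdot z_1$, and $z'=z_{a+j+1}$ is a nonzero point of $G\cdot z_1$. By \eqref{HJ}, the decrease of $\theta_j$ contributes $-\pi|z'|^2$ to the derivative of $F$, while the motion $\dot k_j=\zeta k_j$ contributes $\mu_0(z')(\zeta)$. By \eqref{gap}, some $\zeta$ of length $\Lambda$ makes the second term at least $2\pi|z'|^2$.

The resulting flow preserves the condition $F\geq0$. Each $k_j$ starts at the identity and travels a distance at most $\Lambda\theta\le\epsilon$, so it stays in $U$. This gives the map.

\emph{Step 2: a lower bound.} Replace each $\sigma_j$ by $-i$. By \eqref{small} and Lemma \ref{basic}(1),
\[
\ind A''\ge\ind A'\ge N\big(\tfrac{M+1}2+\lfloor m\theta-\tfrac a4\rfloor\big).
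\]

\emph{Step 3: an upper bound.} By \eqref{small}, $A''$ lies in the set $A(\cdot)$ of the family $(i,\dots,i,k_1,\dots,k_m,1,\dots,1)$ over $U^m$. Let $\kappa$ be the broken geodesic with steps $k_1,\dots,k_m$. Apart from the scalars, our tuple is the discretization of $\kappa$ run during the interval $[\frac aM,\frac{a+m}M]$. Interpolate linearly between this parametrization and the uniform one, and at the same time spread the scalar angles evenly. No entry acquires the eigenvalue $-1$, and the product does not change. We arrive at the discretization of $e^{2\pi i(a/4)s}\kappa(s)$.

By Lemma \ref{lift}, $\kappa$ is homotopic with fixed endpoints to a family in $\cB_n$, with $n$ independent of $M$. For large $M$, Lemma \ref{basic}(3) and Proposition \ref{bound} give
\[
\ind A''\le N\big(\tfrac{M+1}2+\tfrac a4\big)+c .
\]

Thus $N\lfloor m\theta-\frac a4\rfloor\le\frac{Na}4+c$ for every $m$. This is absurd, since $a$, $\theta$ and $c$ do not depend on $m$.
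\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The level set defining $X$ does not contain $0$, so $\tau\neq0$ on $\mathfrak g'$. By homogeneity, radial projection embeds this level set in the unit sphere. Pull a Hamiltonian generating $\varphi$ back to the level set, and extend it to a smooth $G'$-invariant function on $V\setminus\{0\}$, homogeneous of degree $2$. Its conical map $\Phi$ preserves the level set and covers $\varphi$.

The element $(x,x)$ is admissible for the group $G_1\times G_2$ acting on $V\oplus V$. The cone of this group is
\[
Z=\{(z_1,z_2)\in Z_1\times Z_2:|z_1|=|z_2|\},
\]
where $Z_j$ is the cone of $G_j$. The map $\Phi\times\Phi^{-1}$ is generated by an invariant homogeneous Hamiltonian, smooth where $z_1\neq0$ and $z_2\neq0$. Along trajectories starting on $Z$, the ratio $|z_1|/|z_2|$ stays in a compact subinterval of $(0,\infty)$. Multiplying the Hamiltonian by a cutoff function of this ratio makes it smooth without affecting these trajectories. The exchange of the two summands is the time-one map of a unitary flow commuting with $(x,x)$. So Proposition \ref{leafwise} applies to a conical map which on $Z$ equals
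\[
(z_1,z_2)\mapsto(\Phi^{-1}z_2,\Phi z_1).
\]
We obtain $(z_1,z_2)\in Z$ with $\Phi z_1\in G_2\cdot z_2$. After rescaling so that $|z_1|^2=N$, the point $z_1$ projects to $L_{G_1}$ and $\Phi z_1$ projects to $L_{G_2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{proj}]
Let $G'$ be the group of scalars, $G_j=K_jG'$ and $x=e^{2\pi i/p}$. Then $X=\P(V)$ and $L_{G_j}=\mu_j^{-1}(0)$. All the $a_\nu$ equal $1$, so (B1) holds and (B2) is $(C_p)$.
\end{proof}

\section{The Lagrangian orbits of simple groups in projective space}

We return to a compact connected group $K\subset\SU(V)$. Recall that $j$ is an \emph{exponent} of $K$ if its semisimple part has a basic invariant polynomial of degree $j+1$. We normalize the Dynkin index so that it is $1$ for $\SU(n)$ on $\C^n$.

\subsection{Exponents and Chern classes}
The class $c_\lambda$ is the total Chern class of a virtual bundle on $K/T$, with power sums $s_j=\sum_\nu\lfloor\pair\nu\lambda\rfloor\nu^j$. Each irreducible summand of $V$ gives a trivial bundle. So the exponents in $c_\lambda$ and the coefficients in $s_j$ may be changed by an integer that is constant on each summand. If $c_\lambda\equiv1$ modulo $p$, then $s_j\equiv0$ for all $j>0$.

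\begin{lemma}\label{exponents}
Let $\lambda$ be a coweight.
\begin{enumerate}
\item For $j>0$ we have $s_j=0$ unless $j$ is an exponent.
\item Suppose that $c_\lambda\not\equiv1$ modulo $p$, and let $c_j$ be its first nonzero Chern class modulo $p$. Then $j$ is an exponent, and $j=ip^a$ with $1\le i<p$.
\item If $K$ is simple and $p$ divides the Dynkin index of $V$, then $c_1\equiv0$ modulo $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The ring $H^*(K/T;\Z)$ has no torsion, so we may work rationally. The fractional part of $\pair\nu\lambda$ is constant on each irreducible summand. Hence $(j+1)s_j$ is the derivative along $\lambda$ of the invariant polynomial $\sum\nu^{j+1}$. If $j$ is not an exponent, this invariant is decomposable. Its derivative then lies in the ideal generated by invariants of positive degree, which is zero in cohomology.

(2) Write $c_\lambda=\prod_l(1-b_l)$ with $b_l\in H^{2l}(K/T;\Z)$. Then $p$ divides $b_l$ for $l<j$ but does not divide $b_j$. Taking logarithms gives
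\[
(-1)^js_j=\textstyle\sum_{l\mid j}l\,b_l^{j/l}.
\]
Let $j=ip^a$ with $p\nmid i$. Every term with $l<j$ is divisible by $p^{a+1}$, while $jb_j$ is not. So $s_j\neq0$, and $j$ is an exponent by (1).

Next, Wu's formula says that $P^kc_l\equiv\binom{l-1}kc_{l+k(p-1)}$ modulo decomposable classes, where $P^k=Sq^{2k}$ if $p=2$. If $i>p$, take $k=p^a$ and $l=j-k(p-1)$. By Lucas' theorem the binomial coefficient is $i$ modulo $p$. This gives $c_j\equiv0$, a contradiction.

(3) The class $c_1=\sum\pair\nu\lambda\nu$ is the Dynkin index times the image of $\lambda$ under the basic inner product, and this image is a weight.
\end{proof}

Before turning to the list we record a consequence valid for all representations.

\begin{corollary}\label{products}
Let $r\geq1$ divide no exponent of $K\subset\SU(V)$. Then the zero level of the moment map in $\P(V)^r$ is non-displaceable. If moreover $r$ divides $N$, the same holds in the Grassmannian of $r$-planes in $V$.
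\end{corollary}
\begin{proof}
Apply Theorem \ref{main} to $V\otimes\C^r$ and $G=KG'$, where $G'$ is $\U(1)^r$ or $\U(r)$. Choose a prime $p\equiv1\pmod r$ with $p>\dim K$. Let $x\in\U(1)^r$ have entries $e^{2\pi ia_l/p}$, where $a_1,\dots,a_r$ are the $r$-th roots of unity in $\F_p$.

Condition (B1) holds for the coroots of $K$ because $\sum\pair\nu{\alpha^\vee}=0$. For those of $\SU(r)$ it reads $(a_l/a_{l'})^N=1$, which is true if $r$ divides $N$. The coweights of $G_x$ are those of $K$, and the class in (B2) is $\prod_\nu(1-(-\nu)^r)^{\lfloor\pair\nu\lambda\rfloor}$. Its logarithm is a combination of the $s_{rj}$, and these vanish by Lemma \ref{exponents}(1).
\end{proof}

\begin{remark}
The hypothesis holds whenever $r$ exceeds all the exponents. For $\SU(n)$ on $\C^n$ this means $r\ge n$, and the zero level in $\P(V)^r$ is empty for $r<n$. The case $r=n+1$ is the non-displaceability theorem of Smith \cite{Sm2}.
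\end{remark}

\subsection{The individual cases}
We follow the numbering of \cite[Table 1]{BG}.

For $K=\SU(m)$ it suffices, by Remark \ref{generating}, to test the first fundamental coweight. The class $c=c_\lambda$ then comes from $H^*(\C\P^{m-1})=\Z[y]/(y^m)$. Let $\ell$ be the line bundle with Chern class $y$. Up to trivial bundles, the virtual bundles attached to $\Lambda_1$, $2\Lambda_1$, $\Lambda_2$ and $\Lambda_3$ are, respectively,
\[
\ell,\qquad m\ell+\ell^2,\qquad m\ell-\ell^2,\qquad\tbinom m2\ell-m\ell^2+\ell^3 .
\]
We also use that $(1+y)^k\equiv1$ modulo $(p,y^m)$ exactly when the largest power of $p$ dividing $k$ is at least $m$.

\begin{itemize}
\item \emph{Cases 2, 10, 12, 13, 14, 21.} Here $K\subset\SO(N)$ and the orbit is $\R\P^{N-1}$. The first coordinate coweight of $\SO(N)$ is generating and gives $c=(1+y)/(1-y)$, with $y$ the first coordinate weight. So $(C_2)$ holds, by Remark \ref{generating}.

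\item \emph{Case 1.} We have $c=(1+y)^n(1+2y)$, so $s_1=(n+2)y$ and $s_2=(n+4)y^2$. This forces $p=2$, also when $n=2$. Then $c\equiv1$ exactly when $n$ is a power of $2$.

\item \emph{Case 3.} We have $c=(1+y)^n$, so $n$ must be a power of $p$, and this suffices.

\item \emph{Cases 4 and 5.} We have $c=(1+y)^k(1+2y)^{-1}$, with $k=m=2n$ in the first case and $k=m+1=2n+2$ in the second. The coefficients of $s_1$ and $s_2$ differ by $2$, so $p=2$. Then $c\equiv1$ exactly when $k$ is a power of $2$.

\item \emph{Case 6.} We have $c=1+10y$, so $p=2$ or $p=5$. These are the primes found in \cite{EL1,Ko}.

\item \emph{Cases 7, 8, 9.} We have $c=(1+y)^{\binom m2}(1+2y)^{-m}(1+3y)$. For $m=6$ and $p=2$ this is $(1+y)^{16}=1$. For $m=7$ we get $s_2=2y^2$, so $p=2$, but then $c\equiv(1+y)^{22}\not\equiv1$. For $m=8$ we get $s_2=5y^2$ and $s_3=-9y^3$, so no prime works.

\item \emph{Case 11.} The weights are $\pm e_1\pm e_2\pm e_3$ and $\pm e_j$. The coweight $(\frac12,\frac12,\frac12)$ gives $s_1=5(e_1+e_2+e_3)$, so $p=5$. The coweight $(1,0,0)$ gives $s_3=-14e_1^3$, which is nonzero modulo $5$. So no prime works.

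\item \emph{Case 15.} The exponents of $\Spin(10)$ are $1,3,4,5,7$, and a half-spin representation has index $4$. By Lemma \ref{exponents}, its Chern classes $c_1,c_2,c_3$ vanish modulo $2$. For the sum of two copies the total class is squared, so $c_1,\dots,c_7$ vanish. Lemma \ref{exponents}(2) now gives $(C_2)$.

\item \emph{Cases 16, 17, 18, 20.} For $\Spin(11)$, $\Spin(12)$, $\Spin(14)$ and ${\rm E}_7$, the only exponent which is a power of $2$ is $1$. The Dynkin indices are $8$, $8$, $16$ and $12$. Lemma \ref{exponents} gives $(C_2)$.

\item \emph{Case 19.} The exponents of ${\rm E}_6$ are $1,4,5,7,8,11$, and only the first has the form $3^a$ or $2\cdot3^a$. The Dynkin index is $6$, so $(C_3)$ holds.
\end{itemize}

Together with Theorem \ref{proj}, this proves Theorem \ref{list}.

\begin{center}
\textbf{Table 1:} Non-displaceable Lagrangian orbits of simple groups
\end{center}
\[
\begin{array}{|l|l|l|l|l|}\hline
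\text{case}&K&V&\text{condition}&p\\\hline
1&\SU(n)&2\Lambda_1&n=2^a&2\\
3&\SU(n)&\Lambda_1^{\oplus n}&n=p^a&p\\
4&\SU(2n)&\Lambda_2&n=2^a&2\\
5&\SU(2n+1)&\Lambda_2\oplus\Lambda_1&n+1=2^a&2\\
6&\SU(2)&3\Lambda_1&&2,\,5\\
7&\SU(6)&\Lambda_3&&2\\
15&\Spin(10)&\Lambda_e\oplus\Lambda_e&&2\\
16&\Spin(11)&\text{spin}&&2\\
17&\Spin(12)&\Lambda_e&&2\\
18&\Spin(14)&\Lambda_e&&2\\
19&{\rm E}_6&\C^{27}&&3\\
20&{\rm E}_7&\C^{56}&&2\\
2,10,12,13,14,21&K\subset\SO(N)&\C^N&&2\\\hline
\end{array}
\]
Here $\Lambda_e$ is a half-spin representation, and the last column gives primes for which $(C_p)$ holds. By Theorem \ref{proj}, two orbits in the same projective space which share a prime cannot be separated by a Hamiltonian isotopy. In particular, those with $p=2$ meet every Hamiltonian image of $\R\P^{N-1}$.

\end{document}
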